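\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newtheorem*{defn}{Definition}
\newtheorem*{uvthm}{Approximation Theorem}

\begin{document}

\title{Nonresolvable homology $5$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for each integer $k$ there is a compact ANR homology
5-manifold with Quinn index $1+8k$ which is homotopy equivalent to $S^5$
and has the disjoint discs property.
Thus the resolution conjecture is false in dimension 5,
and Cannon's conjectured characterization of manifolds of dimension
$\geq5$ fails in the one remaining dimension.
\end{abstract}

\keywords{disjoint discs, homology equivalence, homology manifold,
$PD$-pair, resolution}

\subjclass{57P05, 57P10, 57R67}

\maketitle

A {\it homology $n$-manifold\/} is a finite-dimensional locally compact ANR
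with the local homology groups of $\mathbb{R}^n$,
and a {\it resolution\/} of it is a proper cell-like map onto it
from a topological $n$-manifold.
Edwards showed that if $n\geq5$ then a resolvable homology $n$-manifold
is a manifold provided it has the {\it disjoint discs property}:
any two maps of $D^2$ into it can be approximated by maps
with disjoint images \cite{Ed}.
Cannon conjectured that resolutions always exist,
and that for $n\geq5$ the disjoint discs property alone
distinguishes manifolds among homology manifolds \cite{Ca}.
Quinn found a locally defined index $I(X)\in1+8\mathbb{Z}$
such that a connected homology manifold $X$ of dimension $\geq5$
is resolvable if and only if $I(X)=1$ \cite{Q83,Q87}.

Bryant, Ferry, Mio and Weinberger realized all values of the index
in each dimension $n\geq6$ \cite{BFMW}.
Their construction applies controlled Wall realization and
$UV^1$-approximation to hypersurfaces, which must have dimension at least 5.
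An extension to $n=5$ has been attributed to unpublished work
of Ferry and Johnston.
We know of no written account of this,
and the case is listed as open in \cite{HR}.
We shall realize every value of the index by a homology 5-manifold
with the disjoint discs property.

Our starting point is the argument by which Hillman showed that
$PD_3$-complexes bound \cite{Hi}.
Duality for a pair sees the boundary only through its homology with
coefficients from the ambient space.
Hence we may attach to a manifold the mapping cylinder of a suitable
homology equivalence of 3-manifolds, and still have a $PD$-pair.
In \S1 we use this to make one $PD_5$-pair with fundamental group
$\mathbb{Z}^5$.
Its finite covers, which we call blocks,
are the only singular pieces that we need.
In \S2 we show by classical surgery that blocks of opposite sign may be
created and cancelled in pairs.

The main step is in \S3, where an Eilenberg swindle replaces a block by an
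arbitrarily fine one, in a prescribed position.
In \S4 we iterate this and pass to the inverse limit,
and in the final section we compute the index.
The plan of taking a limit of ever better controlled $PD$-complexes,
related by $UV^1$ maps, is that of \cite{BFMW},
and the use of covers of tori to gain control goes back to Kirby and to
Farrell and Hsiang.
The swindle takes the place of controlled surgery,
which enters only in reading off the index.
We do not use the assertion that all homology manifolds have
Euclidean normal bundles, which has recently been
called into question (see \cite{LV}).

\section{homology equivalences and blocks}

Let $T=\mathbb{R}^5/\mathbb{Z}^5$, with the flat metric, and let $G=\pi_1(T)$.
A {\it space over $T$\/} is a compact polyhedron $Y$ with a map $c:Y\to{T}$.
For $j\geq0$ let
\[
Y^{(j)}=\{(y,t)\in{Y\times{T}}\mid{c(y)=2^jt}\},
\qquad c_j(y,t)=t.
\]
This is a finite cover of $Y$, and is a space over $T$ by means of $c_j$.
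Clearly $(Y^{(1)})^{(j)}=Y^{(j+1)}$.
We shall often use the following observation.
If we fix a triangulation of $Y$, or a homotopy in $Y$ with compact domain,
then the lifts of the simplices or tracks to $Y^{(j)}$
have images of diameter $O(2^{-j})$ under $c_j$.

A {\it framed\/} manifold is a compact smooth manifold with a trivialization
of its stable tangent bundle,
and a minus sign denotes the opposite framing and orientation.
A degree-1 map with framed domain is regarded as a normal map,
with trivial bundle over the range.
The surgery obstruction over $\mathbb{Z}[G]$ is defined whenever the map of
boundaries is a $\mathbb{Z}[G]$-homology equivalence \cite{CS}.

Let $\mu:M^8\to{S^8}$ be the PL normal map from the Milnor manifold,
whose obstruction generates $L_8(\mathbb{Z})$.
Let $\lambda\in{L_4(\mathbb{Z}[\mathbb{Z}^4])}$ and
$\theta\in{L_5(\mathbb{Z}[G])}$ correspond under periodicity to the
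obstructions of $T^4\times\mu$ and $T\times\mu$.
Then $\theta=\lambda\times{S^1}$.
The pullback of $T\times\mu$ over the covering $t\mapsto2t$ is again
$T\times\mu$, and so {\it $\theta$ is fixed by the transfer for this covering}.

Let $H_0$ be the boundary connected sum of four copies of $S^1\times{D^3}$,
with a framing and with a map to $T^4$ which induces abelianization.
Let $H=H_0\times{S^1}$ and $N=\partial{H}$.
These are framed manifolds over $T$, and $H$ has a 2-dimensional spine.

\begin{lemma}
\label{real}
There is a framed cobordism $V$ from $N$ to a connected $4$-manifold $N'$,
and a degree-$1$ map $V\to{N\times[0,1]}$ with surgery obstruction $\theta$,
which is the identity on $N$ and restricts to a
$\mathbb{Z}[G]$-homology equivalence $h:N'\to{N}$.
\end{lemma}

\begin{proof}
Represent $\lambda$ by a nonsingular quadratic form on a free module
of rank $r$, and lift its coefficients to $\mathbb{Z}[\pi_1(\partial{H_0})]$.
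Move a trivial 0-framed link of $r$ components in $\partial{H_0}$
by a regular homotopy whose trace has these intersection and
self-intersection numbers,
and attach 2-handles to $\partial{H_0}\times[0,1]$ along the result.
As in \cite[Theorem 5.8]{Wa}, we obtain a framed cobordism $V_0$ and a
degree-1 map $V_0\to\partial{H_0}\times[0,1]$.
Its only nonzero kernel over $\mathbb{Z}[\mathbb{Z}^4]$ is $K_2(V_0)$,
which carries the given form.
The homomorphism $K_2(V_0)\to{K_2(V_0,\partial{V_0})}$ is the adjoint
of this form, and so is an isomorphism.
Hence the new boundary 3-manifold maps to $\partial{H_0}$ by a
$\mathbb{Z}[\mathbb{Z}^4]$-homology equivalence.
Now take the product with $S^1$.
\end{proof}

We may assume that $h$ is simplicial.
Let $C=H\cup_NMCyl(h)$, with boundary $N'$.
The cylinder gives a retraction $(C,N')\to(H,N)$,
by which $C$ is a space over $T$.
If we project $V$ to $N$ and then slide a collar of $N'$ along the rays of
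the cylinder we obtain a degree-1 map $V\to{MCyl(h)}$,
which is the identity on $N$ and on $N'$ and has the same kernel as before.

The kernel of $\pi_1(N')\to{G}$ is the normal closure of finitely many
disjoint embedded circles.
Let $E$ be obtained from $C$ by adding a collar to $N'$ and attaching
2-handles along these circles, in such a way that the framing extends.
The map $c$ extends over $E$.

\begin{lemma}
\label{block}
The pair $(E,\partial{E})$ is a $2$-connected oriented $PD_5$-pair,
and $c$ induces an isomorphism $\pi_1(E)\cong{G}$.
There is a framed manifold $M$ and a degree-$1$ map $M\to{E}$
which is the identity on the boundary and has surgery obstruction $\theta$.
\end{lemma}

\begin{proof}
Since $h$ has degree 1, $\pi_1(N')$ maps onto $\pi_1(N)$,
and hence onto $\pi_1(C)$.
Therefore $\pi_1(\partial{E})\cong\pi_1(E)\cong{G}$.
The retraction $(C,N')\to(H,N)$ is a $\mathbb{Z}[G]$-homology equivalence
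of pairs, and so $(C,N')$ satisfies duality with coefficients
$\mathbb{Z}[G]$, by naturality of cap product.
(This is the argument of \cite[Theorem 1]{Hi}.)
Adding a manifold cobordism preserves such duality,
and so $(E,\partial{E})$ is a $PD_5$-pair.

As $E$ is homotopy equivalent to a 2-complex,
\[
H_i(E,\partial{E};\mathbb{Z}[G])\cong{H^{5-i}(E;\mathbb{Z}[G])}=0
\]
for $i\leq2$.
Thus the pair is 2-connected, by the Hurewicz Theorem.
We obtain $M$ from $E$ on replacing $MCyl(h)$ by $V$.
\end{proof}

\begin{defn}
A block of level $j$ is a copy of $E^{(j)}$ or of $-E^{(j)}$.
A block manifold is a polyhedron obtained from a framed $5$-manifold $W$,
its manifold part, by attaching blocks along some of the components of
$\partial{W}$, compatibly with the framings.
The remaining components form its boundary.
\end{defn}

\section{creation and cancellation}

We shall need to place handles of index at most 2 accurately.

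\begin{lemma}
\label{embed}
Let $W$ and $Y$ be framed $5$-manifolds having in common a union
$\partial_0Y$ of framed boundary components (possibly empty).
Suppose that $Y$ is a regular neighbourhood of $\partial_0Y\cup{L}$,
where $\dim{L}\leq2$, and let $r$ be the retraction of $Y$ onto this spine.
If $\alpha:\partial_0Y\cup{L}\to{W}$ is the identity on $\partial_0Y$
then $\alpha{r}$ may be approximated arbitrarily closely by embeddings
which are the identity on $\partial_0Y$,
take the rest of $Y$ into the interior of $W$,
and preserve the framings up to homotopy rel $\partial_0Y$.
\end{lemma}

\begin{proof}
The framings cover $\alpha$ by a stable isomorphism of tangent bundles,
which desuspends since $\dim{L}\leq2$.
By immersion theory \cite{Hr}, $\alpha$ is approximated by an immersion of
a neighbourhood of the spine, with differential in this homotopy class.
Since $2+2<5$, we may assume that the immersion embeds the spine,
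and hence some smaller neighbourhood.
Now shrink $Y$ into that neighbourhood along the rays of $r$.
\end{proof}

When we use this lemma we shall adjust the framing of $W$ by a homotopy,
so that the embedding preserves framings exactly.

Let $A$ be a framed regular neighbourhood of the 2-skeleton of $T$,
and let $c:A\to{T}$ be the inclusion.

\begin{lemma}
\label{create}
There is a block manifold $A'$ with just two blocks, $-E$ and $E^{(1)}$,
and a homotopy equivalence $a:A'\to{A}$ which is the identity on the
framed boundary.
The restriction of $ca$ to each block is homotopic to the given map
from that block to $T$.
\end{lemma}

\begin{proof}
The maps from $H$ and $H^{(1)}$ to $T$ compress into $A$.
By Lemma \ref{embed} they are homotopic to disjoint framed embeddings of
$-H$ and $H^{(1)}$.
Let $A_o$ be the closure of the complement of the images in $A$.
Then $\pi_1(A_o)\cong{G}$, by general position.
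As in Lemma \ref{block},
\[
P=A_o\cup{MCyl(h)}\cup{MCyl(h^{(1)})}
\]
is the ambient space of a $PD_5$-pair, with boundary
$\partial{A}\sqcup{N'}\sqcup{N'^{(1)}}$.
The degree-1 map $A_o\cup-V\cup{V^{(1)}}\to{P}$ is the identity
on the boundary.
Its kernel is the sum of the kernels for $-V$ and $V^{(1)}$,
and so its surgery obstruction is $-\theta+\theta=0$,
since $\theta$ is fixed by the transfer.
Hence there is a framed manifold $W$ and a homotopy equivalence $W\to{P}$
which is the identity on the boundary \cite[Theorem 3.2]{Wa}.

Let $A'=W\cup-C\cup{C^{(1)}}$.
The composite $W\to{P}\to{A_o}$ and the retractions of $C$ and $C^{(1)}$
together define $a:A'\to{A}$.
This induces isomorphisms on fundamental groups and on homology with
coefficients $\mathbb{Z}[G]$, by the Van Kampen and Mayer-Vietoris Theorems,
and so is a homotopy equivalence.

The attaching circles for the 2-handles of $-E$ and $E^{(1)}$ are
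null-homotopic in $W$, since $\pi_1(W)\cong{G}$.
By Lemma \ref{embed} we may enlarge $-C$ and $C^{(1)}$ to disjoint blocks
inside $A'$.
The final assertion holds since $T$ is aspherical and $\pi_1(C)$
maps onto $\pi_1(E)$.
\end{proof}

\begin{lemma}
\label{start}
There is a closed block manifold $X_0\simeq{S^5}$ whose only block is $E$
and whose manifold part is $1$-connected.
\end{lemma}

\begin{proof}
Repeat the argument of Lemma \ref{create}, with one copy of $H$
embedded in $S^5$.
The obstruction now lies in $L_5(\mathbb{Z})=0$.
\end{proof}

Add collars to $E\sqcup-E$, join the two components by a 1-handle,
and attach five 2-handles which identify corresponding generators of the
two copies of $G$.
We may do this so that the framings and the maps to $T$ extend.
The result is a block manifold $D=(E\sqcup-E)\cup{Y}$ over $T$,
with $\pi_1(D)\cong{G}$.
Its manifold part $Y$ is as in Lemma \ref{embed},
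with $\partial_0Y=\partial(E\sqcup-E)$.

\begin{lemma}
\label{cancel}
There is a framed manifold $D'$ and a homotopy equivalence $D'\to{D}$
which is the identity on the framed boundary.
\end{lemma}

\begin{proof}
The pair $(D,\partial{D})$ is a $PD_5$-pair, and the degree-1 map
${(M\sqcup-M)\cup{Y}\to{D}}$ has obstruction $\theta-\theta=0$.
\end{proof}

The maps $A'\to{A}$ and $D'\to{D}$ are homotopy equivalences rel boundary.
We now fix these maps, their inverses, the associated homotopies,
the homotopies of Lemma \ref{create},
and deformations of $A$ and $Y$ onto their spines.
We also fix a triangulation of $E$ and a deformation rel $\partial{E}$ of
its 2-skeleton into $\partial{E}$.
We call these data the {\it models}.
They lift to the covers of each level $j$,
where all the tracks have diameter $O(2^{-j})$ in $T$.

\section{moving a block}

Let $p:X\to{B}$ be a map to a metric space.
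A homotopy in $X$ is an {\it $\eta$-homotopy over $B$\/} if the images of its
tracks have diameter $<\eta$.
A map $f:X'\to{X}$ is an {\it $\eta$-equivalence over $B$\/} if it has a
homotopy inverse for which both homotopies are $\eta$-homotopies over $B$
(where $X'$ is mapped to $B$ by $pf$).

The map $f$ is {\it $UV^1(\eta)$ over $B$\/} if it has the following
lifting property.
Given a compact polyhedral pair $(L,L_0)$ with $\dim{L}\leq2$,
and maps $\alpha:L\to{X}$ and $\alpha_0:L_0\to{X'}$ with
$f\alpha_0=\alpha|_{L_0}$,
there is an extension $\alpha'$ of $\alpha_0$ over $L$ such that $f\alpha'$
is $\eta$-homotopic over $B$ to $\alpha$, rel $L_0$.
It is $UV^1$ if this holds for all $\eta>0$ when $p$ is the identity of $X$.

We shall use the controlled form of the Bestvina-Walsh Theorem due to
Bryant, Ferry and Mio \cite{BFM}, in the following special case.

\begin{uvthm}
There is a constant $\kappa$ with the following property.
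Let $W$ be a compact connected $5$-manifold, $X$ a connected finite
polyhedron and $p:X\to{B}$ a map to a metric space.
If $f:W\to{X}$ is $UV^1(\eta)$ over $B$ then it is
$\kappa\eta$-homotopic over $B$, rel $\partial{W}$, to a $UV^1$ map.
\end{uvthm}

A map $g:T\to{B}$ is {\it $\delta$-fine at level $j$\/} if it takes sets of
diameter $\leq2^{-j}$ to sets of diameter $<\delta$.

\begin{defn}
Let $X=W\cup{E^{(j)}}$ be a closed connected block manifold with one block.
A map $p:X\to{B}$ is $\delta$-adapted to $g:T\to{B}$ if $p|_W$ is $UV^1$,
$p|_{E^{(j)}}=gc_j$, and $g$ is $\delta$-fine at level $j$.
\end{defn}

It is essential that the number $\delta$ in the next theorem
does not depend on $X$.

\begin{theorem}
\label{step}
For each finite polyhedron $B$ with a metric and each $\varepsilon>0$
there is a $\delta>0$ with the following property.
Let $p:X\to{B}$ be $\delta$-adapted to $g$,
let $g':T\to{X}$ be a map such that $pg'\simeq{g}$, and let $\delta'>0$.
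Then there is a map $p':X'\to{X}$ which is $\delta'$-adapted to $g'$
and is an $\varepsilon$-equivalence over $B$.
The level of the block of $X'$ may be taken arbitrarily large.
\end{theorem}

\begin{proof}
We say that a distance or a homotopy is {\it small\/} if its size in $B$
is bounded by a function of $\delta$ which tends to 0 with $\delta$
and depends only on $B$ and the models.
Since $B$ is a compact ANR, maps into $B$ which are a small distance apart
are related by a small homotopy.
A small homotopy of the restriction of a map to a subpolyhedron
extends to a small homotopy of the map.
A small equivalence is $UV^1(\eta)$ over $B$ with $\eta$ small,
since its mapping cylinder has a small strong deformation retraction
onto the domain.

We need one further observation.
Suppose that a block manifold is mapped to $B$, and that on each block,
of level $l$ say, the map is a small distance from the composite of $c_l$
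with a map which is $\delta$-fine at level $l$. Then
\begin{itemize}
\item[$(*)$]
any map of a 2-dimensional polyhedron into the block manifold may be pushed
into the manifold part by a small homotopy,
which does not move points already there.
\end{itemize}
For we may push the map into the 2-skeleton of each block,
and then use the lift of the model deformation.

{\it Choice of a path.}
Let $j$ be the level of the block of $X$,
and choose a homotopy from $g$ to $pg'$.
There is a level $J>j$, as large as we please, at which all stages of this
homotopy are $\delta$-fine and $g'$ is $\delta'$-fine.
By first repeating $g$ until level $J$ is reached,
and then taking short steps along the homotopy, we obtain maps
\[
g=g_0,\ g_1,\ \dots,\ g_m=pg'
\]
such that $j+m\geq{J}$, consecutive maps are within $\delta$ of each other,
and $g_s$ is $\delta$-fine at level $j+s$.
We have no bound on $m$, and none of the estimates below involve it.

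{\it Creation.}
For $0\leq{s}<m-1$ we lift the restriction of $g_{s+1}c_{j+s}$ to the spine
of $A^{(j+s)}$ to a map into $W$, with small error.
This is possible since $p|_W$ is $UV^1$.
For $s=m-1$ we instead push the restriction of $g'c_{j+m-1}$ to the spine
into $W$, by $(*)$.
Lemma \ref{embed}, applied to the disjoint union,
gives disjoint framed embeddings
\[
\iota_s:A^{(j+s)}\to{W},\qquad0\leq{s}<m,
\]
such that $p\iota_s$ is a small distance from $g_{s+1}c_{j+s}$.
Moreover, $\iota_{m-1}$ is homotopic in $X$ to $g'c_{j+m-1}$,
by a small homotopy.

Replace the image of each $\iota_s$ by $A'^{(j+s)}$.
This gives a block manifold $X''$, with manifold part $W''$ say,
and a homotopy equivalence $u:X''\to{X}$.
The inverse and the homotopies are lifted from the models and are supported
in these disjoint pieces, and so $u$ is a small equivalence.
The blocks of $X''$ are
\[
E^{(j)},\quad(-E^{(j)},E^{(j+1)}),\quad\dots,\quad
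(-E^{(j+m-1)},E^{(j+m)}),
\]
where the brackets enclose pairs created together.
On each block of level $j+s$ the map $pu$ is a small distance from
$g_sc_{j+s}$, by the final assertion of Lemma \ref{create}.
For the same reason, the restriction of $u$ to the last block is homotopic
in $X$ to $g'c_{j+m}$, by a small homotopy.

{\it Cancellation.}
Relative lifting problems of dimension $\leq2$ for the map $pu:W''\to{B}$
can be solved with small error.
To see this, consider first such a problem for $p:X\to{B}$.
We push the given partial lift into $W$ by $(*)$,
use the fact that $p|_W$ is $UV^1$,
and restore the partial lift by homotopy extension.
We may then lift through the small equivalence $u$,
and finally push into $W''$ by $(*)$ again.

For $0\leq{s}<m$ identify $\partial_0Y^{(j+s)}$ with the union of the
boundaries of the two blocks of level $j+s$.
After a small homotopy, the restriction of $g_sc_{j+s}$ to the spine of
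$Y^{(j+s)}$ agrees with $pu$ on this union.
It therefore has an approximate lift to $W''$ which is the identity there.
By Lemma \ref{embed} we may embed the manifolds $Y^{(j+s)}$ disjointly
in $W''$.
Thus all blocks but the last lie in disjoint copies of
$D^{(j)},\dots,D^{(j+m-1)}$,
and on $D^{(j+s)}$ the map $pu$ is a small distance from $g_sc_{j+s}$.

Replace each $D^{(j+s)}$ by the framed manifold $D'^{(j+s)}$.
We obtain a block manifold $X'=W'\cup{E^{(j+m)}}$ and,
as before, a small equivalence $X'\to{X''}$,
which is the identity on the remaining block.
Let $f:X'\to{X}$ be its composite with $u$.

{\it Adjustment of the map.}
After a small homotopy we may assume that $f=g'c_{j+m}$ on the block.
Since $f$ is a small equivalence, it follows from $(*)$ that $W'$ is
connected and that $f|_{W'}$ is $UV^1(\eta)$ over $B$, with $\eta$ small.
By the Approximation Theorem, a further small homotopy,
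fixed on the block, gives a map $p'$ whose restriction to $W'$ is $UV^1$.
Then $p'$ is $\delta'$-adapted to $g'$.
It is still a small equivalence,
and so is an $\varepsilon$-equivalence over $B$
if $\delta$ is sufficiently small.
\end{proof}

\section{the limit}

A finite 5-dimensional polyhedron $X$ with a fundamental cycle $z$ and a map
to $B$ is {\it $\eta$-Poincar\'e over $B$\/} if it has a triangulation for
which the simplices have images of diameter $<\eta$, and
$\cap{z}:C^{5-*}(X)\to{C_*(X)}$ has a chain homotopy inverse such that
this inverse and both chain homotopies move supports by less than $\eta$
in $B$.

\begin{lemma}
\label{dual}
There is a constant $\kappa'$, depending only on the models,
such that if $p:X\to{B}$ is $\delta$-adapted to some map then $X$ is
$\kappa'\delta$-Poincar\'e over $B$.
\end{lemma}

\begin{proof}
Give the block $E^{(j)}$ the lifted triangulation,
with the vertices of each simplex ordered as in $E$.
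Extend this to an ordered triangulation of $X$ in which each simplex of $W$
either has image of diameter $<\delta$ or lies in a very thin collar
over a simplex of $\partial{W}$.
The mesh in $B$ is then $O(\delta)$.

The algebraic mapping cone of $\cap{z}$ has the cone of
\[
C^{5-*}(E^{(j)},\partial{E^{(j)}})\to{C_*(E^{(j)})}
\]
as a based subcomplex,
and the quotient is the cone of $C^{5-*}(W)\to{C_*(W,\partial{W})}$.
The quotient has a contraction of radius $O(\delta)$,
by the dual cell proof of duality for manifolds.
The corresponding cone for the universal cover of $E$ is a finite free
$\mathbb{Z}[G]$-complex, and is acyclic, by Lemma \ref{block}.
Fix a $\mathbb{Z}[G]$-linear contraction of it.
On factoring out the action of $2^jG$ we obtain a contraction of our
subcomplex, of radius $O(2^{-j})$ in $T$,
and hence of radius $O(\delta)$ in $B$.

Let $\gamma_E$ and $\gamma_W$ be these two contractions,
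and let $e$ be the off-diagonal part of the differential. Then
\[
\begin{pmatrix}
\gamma_E&-\gamma_Ee\gamma_W\\
0&\gamma_W
\end{pmatrix}
\]
is a contraction of the whole cone, of radius $O(\delta)$.
Its components give the inverse and the chain homotopies.
\end{proof}

Let $X_0$ be as in Lemma \ref{start}, with a metric $\rho_0$.
Fix a map $g_1:T\to{X_0}$ and a number $\varepsilon>0$,
and let $\varepsilon_i=2^{-i}\varepsilon$.
We shall define maps
\[
X_0\xleftarrow{\ p_1\ }X_1\xleftarrow{\ p_2\ }X_2\longleftarrow\cdots
\]
with $p_i$ being $\delta_i$-adapted to a map $g_i:T\to{X_{i-1}}$.
When $X_i$ has been constructed, for $i\geq1$,
we choose a metric $\rho_i$ on it of diameter at most $\varepsilon_i$.
We measure distances in $X_i$ by the sum of $\rho_i$ and the pullbacks of
$\rho_0,\dots,\rho_{i-1}$.

Before constructing $X_i$ we choose $\delta_i\leq\varepsilon_i$ so that
Theorem \ref{step} holds with this $\delta$,
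for $B=X_{i-1}$ and the bound $\varepsilon_i$.
The map from $X_0$ to a point is adapted to the constant map,
since the manifold part of $X_0$ is 1-connected.
Thus Theorem \ref{step}, with $B$ a point and $g'=g_1$,
gives a homotopy equivalence $p_1$ which is $\delta_1$-adapted to $g_1$.
Given $p_i$, choose $g_{i+1}:T\to{X_i}$ with $p_ig_{i+1}\simeq{g_i}$.
The theorem then gives $p_{i+1}$, which is $\delta_{i+1}$-adapted to $g_{i+1}$
and is an $\varepsilon_i$-equivalence over $X_{i-1}$.

\begin{theorem}
\label{limit}
The inverse limit $X=\varprojlim{X_i}$ is a compact homology $5$-manifold
with the disjoint discs property.
For each $i\geq1$ the projection $\pi_i:X\to{X_i}$ is an
$O(\varepsilon_i)$-equivalence over $X_i$.
In particular, $X\simeq{S^5}$.
\end{theorem}

\begin{proof}
Give $Q=\prod_{i\geq0}X_i$ the metric $\sum\rho_i$.
Then $X\subset{Q}$.
We embed $X_i$ in $Q$ by using the bonding maps for the earlier coordinates
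and basepoints for the later ones.
The projections do not increase distances,
$\pi_i$ moves points by at most $\varepsilon_i$,
and a convergent sequence of points $x_l\in{X_l}$ has its limit in $X$.

For $i\geq1$ let $q_i:X_i\to{X_{i+1}}$ be the controlled homotopy inverse of
$p_{i+1}$.
In the metric of $Q$, the map $q_i$ moves points by at most $3\varepsilon_i$,
and the tracks of the two homotopies have diameter at most $3\varepsilon_i$.
Hence the composites $q_l\cdots{q_i}$ converge uniformly to a map
$s_i:X_i\to{X}$, which moves points by at most $6\varepsilon_i$.
There are homotopies
\[
s_l\pi_l=s_{l+1}q_lp_{l+1}\pi_{l+1}\simeq{s_{l+1}\pi_{l+1}}
\]
with tracks of diameter $O(\varepsilon_l)$,
and $s_l\pi_l$ converges uniformly to $id_X$.
On concatenating these for $l\geq{i}$ we obtain an
$O(\varepsilon_i)$-homotopy from $s_i\pi_i$ to $id_X$.
Similarly, the homotopies $p_{l+1}q_l\simeq{id}$,
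precomposed with $q_{l-1}\cdots{q_i}$ and projected to $X_i$,
concatenate to an $O(\varepsilon_i)$-homotopy from the identity
to $\pi_is_i$.
Thus $X$ is $\eta$-dominated by a finite polyhedron for every $\eta>0$,
and so is an ANR, by Hanner's criterion \cite{Ha}.
As an inverse limit of 5-dimensional compacta,
it has dimension at most 5.

We next find the local homology.
Orient the $X_i$ so that the bonding maps have degree 1,
and let $[X]\in{H_5(X)}$ correspond to their fundamental classes.
Fix $x\in{X}$, and let $U_r$ be the open ball of radius $r$ about $x$ in $Q$.
For $Z=X$ or $X_i$ and $r>r'$, cap product with $[Z]$ gives homomorphisms
\[
H^{5-k}(Z\cap{U_r})\to{H_k(Z,Z\setminus\overline{U}_{r'})}.
\]
By Lemma \ref{dual}, $X_i$ is $O(\varepsilon_i)$-Poincar\'e over $Q$.
On applying the chain inverse and the chain homotopies to relative cycles
and to cocycles, we see that the following hold for $Z=X_i$,
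for some $\eta=O(\varepsilon_i)$ and all $r>2\eta$.
\begin{enumerate}[(a)]
\item
The image in $H_k(Z,Z\setminus\overline{U}_{r-2\eta})$ of any class in
$H_k(Z,Z\setminus\overline{U}_r)$ comes from $H^{5-k}(Z\cap{U_{r-\eta}})$.
\item
A class in $H^{5-k}(Z\cap{U_r})$ with image 0 in
$H_k(Z,Z\setminus\overline{U}_{r-\eta})$ restricts to 0 on
$Z\cap{U_{r-2\eta}}$.
\end{enumerate}
The maps $\pi_i$ and $s_i$ preserve fundamental classes,
and they and their homotopies move points by $O(\varepsilon_i)$.
Hence (a) and (b) hold also for $Z=X$,
with $\eta$ a larger multiple of $\varepsilon_i$,
by naturality of cap product.
Since $i$ is arbitrary, they hold for $X$ with arbitrarily small $\eta$.
Therefore the direct limit
\[
\varinjlim_{r\to0}H^{5-k}(X\cap{U_r})\to{H_k(X,X\setminus\{x\})}
\]
is an isomorphism.
As $X$ is locally contractible, the left hand side is the cohomology
of a point.
Thus $X$ is a homology 5-manifold.

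Finally, let $\alpha,\beta:D^2\to{X}$ be maps, and let $i\geq1$.
The restriction of $p_{i+1}$ to the manifold part of $X_{i+1}$ is $UV^1$,
and so $\pi_i\alpha$ and $\pi_i\beta$ have lifts $\alpha_{i+1}$ and
$\beta_{i+1}$ to this 5-manifold, with error less than $\varepsilon_i$.
By general position we may assume that their images are at least $d$ apart,
for some $d$ with $0<d<\varepsilon_i$.
For $l\geq{i+2}$ choose in turn lifts $\alpha_l,\beta_l:D^2\to{X_l}$ of
$\alpha_{l-1}$ and $\beta_{l-1}$, with error less than $2^{-l}d$.
These converge to maps into $X$ which are within $O(\varepsilon_i)$ of
$\alpha$ and $\beta$.
The projections of the limits to $X_{i+1}$ are within $d/4$ of
$\alpha_{i+1}$ and $\beta_{i+1}$, and so the limits have disjoint images.
\end{proof}

\section{the index}

We recall what we need about controlled surgery obstructions
(see \cite{Q83,Q87,BFMW,PQR,PY}).
Let $\mathbb{L}$ be the periodic quadratic $L$-spectrum of $\mathbb{Z}$,
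and let $B$ be a compact finite-dimensional metric ANR.
A degree-1 normal map of dimension $n$ whose range is $\eta$-Poincar\'e
over $B$, and which is the identity on any boundary,
has an obstruction in $H_n(B;\mathbb{L})$,
provided that $\eta$ is less than a constant depending only on $B$ and $n$.
This is determined by the controlled quadratic kernel of the map,
and is unchanged by composition with an $\eta$-equivalence.
It is natural for a given map $B\to{B'}$ once the control is fine enough,
and its image under assembly is the usual surgery obstruction
over $\mathbb{Z}[\pi_1(B)]$.
If the range is a closed connected oriented homology $n$-manifold $X$,
and $B=X$, then $I(X)=1+8\sigma_0$,
where $\sigma_0$ is the image of the obstruction in
$H_n(X;L_0(\mathbb{Z}))\cong\mathbb{Z}$.
(The sign convention for this isomorphism will not matter.)

For the torus, assembly is an isomorphism
$H_5(T;\mathbb{L})\cong{L_5(\mathbb{Z}[G])}$.
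By the product formula, $\theta$ corresponds to the product of the
$L$-theory fundamental class of $T$ with the generator of $L_0(\mathbb{Z})$,
and so its image generates $H_5(T;L_0(\mathbb{Z}))$ \cite{Ra}.

\begin{theorem}
\label{main}
For each integer $k$ there is a compact homology $5$-manifold $X$
which is homotopy equivalent to $S^5$, has the disjoint discs property
and has index $I(X)=1+8k$.
\end{theorem}

\begin{proof}
Since $X_0\simeq{S^5}$, we may take $g_1:T\to{X_0}$ in \S4 to have
any degree $k$.
Let $X$ be the resulting homology manifold,
and write $X_1=W\cup{E^{(j)}}$.
The map of Lemma \ref{block} gives a degree-1 normal map
\[
\varphi:W\cup{M^{(j)}}\to{X_1},
\]
with domain a closed framed manifold.
Its kernel is that of $M^{(j)}\to{E^{(j)}}$.
This is lifted from a fixed finite quadratic Poincar\'e complex over
$\mathbb{Z}[G]$, and so has radius $O(2^{-j})$ over $T$.

We may take $j$ as large as we please, by Theorem \ref{step}.
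The kernel then determines a class $\sigma\in{H_5(T;\mathbb{L})}$,
whose assembly is the $j$-fold transfer of $\theta$, and so is $\theta$.
Since $p_1=g_1c_j$ on the block,
the obstruction of $\varphi$ over $X_0$ is $g_{1*}\sigma$.
Its image in $H_5(X_0;L_0(\mathbb{Z}))\cong\mathbb{Z}$ is $k$,
for a choice of generator which does not depend on $k$.

The map $s_1:X_1\to{X}$ is an $O(\varepsilon)$-equivalence over $X_0$,
by Theorem \ref{limit}, and $\varepsilon$ was chosen after $X_0$.
If $\varepsilon$ is sufficiently small then $s_1\varphi$ and $\varphi$
have the same obstruction over $X_0$.
This is the image of the obstruction of $s_1\varphi$ over $X$ under
the projection $X\to{X_0}$, which is a homotopy equivalence.
Hence $I(X)=1\pm8k$, with sign independent of $k$.
We replace $k$ by $-k$ if necessary.
\end{proof}

\begin{cor}
There are infinitely many compact homology $5$-manifolds,
no two homeomorphic, which have the disjoint discs property and
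in which no nonempty open subset has a resolution.
In particular, they are not manifolds at any point.
\end{cor}

\begin{proof}
Take $k\not=0$ in Theorem \ref{main}.
The index is a topological invariant,
and is unchanged on passing to a connected open subset \cite{Q87}.
\end{proof}

Products of these examples with tori are nonresolvable homology manifolds
of every dimension greater than 5, as first found in \cite{BFMW}.
That paper also gives examples which are not homotopy equivalent
to any closed manifold.
We have not obtained such examples in dimension 5,
since our method needs a map of nonzero degree from a torus.
The inequality $2+2<5$ is used both in Lemma \ref{embed} and in the
Approximation Theorem, and the argument says nothing about dimension 4.

\end{document}
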